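\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\dv}{\operatorname{div}}

\title{Slow motion coupled to an Anosov flow\\ and the Langevin equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we study volume preserving systems in which a slow variable $z$
moves by
\[
\dot z=Y_0(z)+\sum_i a_i(x,z)V_i(z),
\]
while $x$ follows an Anosov flow that depends on $z$ and runs at speed
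$\eps^{-1}$. The $a_i$ have zero mean in $x$. Under two non-degeneracy
hypotheses we prove that the finite dimensional distributions of $z_t$ are within
$O(\sqrt\eps)$, uniformly over all times, of those of the diffusion with generator
\[
L=Y_0-\eps\sum_{i,j}V_i^*D_{ij}V_j ,
\]
where $D$ is the Green--Kubo matrix. The flow of $Y_0$ may be integrable, chaotic
or of mixed type.

For a heavy particle coupled to a geodesic flow of negative curvature we deduce the
Langevin equation, with friction and noise tied by an Einstein relation, on times
of the order of the mass. We also prove that the particle thermalizes on this time
scale. This confirms, for such baths, predictions of Berry--Robbins and Jarzynski,
and gives a rigorous form to a derivation sketched by MacKay.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation: friction produced by chaos}

A heavy body in contact with a heat bath feels a friction and a random force. The
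classical derivations of this fact from mechanics \cite{FKM,DGL} use an infinite
bath. There is a long-standing prediction that a few chaotic degrees of freedom do
the same job. Ott \cite{Ott} and Wilkinson \cite{Wi} computed how a slowly driven
chaotic system absorbs energy. Berry and Robbins \cite{BR} found the force that it
exerts in return, which includes a \emph{deterministic friction}. Jarzynski
\cite{Ja} added the fluctuating force and argued that the heavy body reaches thermal
equilibrium. These arguments are formal.

MacKay \cite{Ma} singled out the case where the fast motion is Anosov, and sketched
a route to a Langevin equation for the slow degrees of freedom. The problem
treated here is to prove that this equation holds for as long as friction needs to
act.

\subsection{Adiabatic invariance}

Let the heavy body have mass $\eps^{-2}$, and measure time so that it moves a unit
distance in unit time. On bounded time intervals it follows an averaged system,
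by the theorems of Anosov \cite{An} and Kasuga \cite{Ka}. The averaged system
conserves the phase volume enclosed by the energy surface of the bath, so it shows
no dissipation. See \cite{STGR} for a discussion of this obstacle to equilibration.

The predicted friction has size $\eps$ and the predicted noise has size $\sqrt\eps$.
Their effect on the adiabatic invariant is of order one only at times
$t\sim\eps^{-1}$. By then the averaged system has run for a very long time. It may
have resonances, separatrices and chaotic zones, and an error estimate based on
Gronwall's inequality is useless.

\subsection{Results beyond averaging}

For hyperbolic fast motion that depends on the slow variable, fluctuations and large
deviations around the averaged motion were studied by Bakhtin \cite{Ba}, Dolgopyat
\cite{Do} and Kifer \cite{Ki}. Diffusion limits at times $\eps^{-1}$ are known when
the averaged vector field vanishes \cite{Do,KM}. The main Hamiltonian example is the
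energy exchange between weakly coupled geodesic flows, due to Dolgopyat and Liverani
\cite{DoL}. Chernov and Dolgopyat \cite{CD} proved diffusion limits for a heavy disc
in a dispersing billiard, in regimes where friction is not yet visible.

The closest results on longer times are those of De Simoi and Liverani
\cite{DL1,DL2}. There the fast motion is an expanding circle map, the slow variable is
one dimensional, and the long time analysis relies on sinks of the averaged equation.
The comparison with small noise diffusions is discussed in \cite{DLPV} and in the survey
\cite{Li2}. A conservative averaged system has no sinks. We know of no earlier theorem
that reaches the diffusive time scale with unrestricted conservative averaged dynamics.

\subsection{Random iteration of cylinder maps}

Our starting point is the scheme of Castej\'on and Kaloshin \cite{CK} for random
compositions of nearly integrable cylinder maps. They regard the hyperbolic part of the
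dynamics as a source of noise. They compute a normal form past first order, since the
drift of the actions only appears at second order. Then they identify the long time
behavior through a martingale problem.

We keep this scheme and change two things. The normal form acts on test functions, is
carried to fourth order, and has coefficients that are bounded only in a weak sense.
Also, \cite{CK} divides phase space into resonant and non-resonant strips, and no such
division exists for a general averaged flow. We use instead an energy estimate in which
the averaged flow drops out.

The other borrowed tools are perturbed test functions \cite{PSV}, standard pairs
\cite{Do}, norms in the style of Gou\"ezel and Liverani \cite{GL}, and the mixed term
used in hypocoercivity by H\'erau \cite{He} and Villani \cite{Vi}.

\section{The model and statement of the main result}

Let $\Sigma$ and $N$ be closed connected manifolds, and write $\xi=(x,z)$ for a point of
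$\cM=\Sigma\times N$. All data are $C^\infty$. Let $\mu$ be a probability measure on $\cM$
with positive density, $\nu$ its projection to $N$, and $m_z$ its conditional measures. Put
$\bar u(z)=\int u(x,z)\,dm_z(x)$. We consider the equation
\begin{equation}\label{eq:system}
\dot\xi=\eps^{-1}X(\xi)+Y(\xi),
\end{equation}
with solutions $\xi_t=(x_t,z_t)$.

\begin{itemize}
\item[{\bf [H0]}] (\emph{conservative Anosov bath}) Both $X$ and $Y$ preserve $\mu$. The field
$X$ is tangent to the fibers $\Sigma\times\{z\}$ and generates an Anosov flow on each of them.
\end{itemize}

We call the flow $\varphi_s$ of $X$ the \emph{frozen flow}. Write the $N$-component of $Y$ as
\[
Y_0(z)+\sum_{i=1}^k a_i(x,z)V_i(z),\qquad \bar a_i=0,
\]
with vector fields $Y_0,V_i$ on $N$. The Green--Kubo matrix is
\[
D_{ij}(z)=\lim_{\lambda\downarrow0}\int_0^\infty e^{-\lambda s}\,
\overline{a_i\cdot(a_j\circ\varphi_s)}(z)\,ds .
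\]
The limit exists and is smooth in $z$ (Proposition \ref{prop:R}). We assume:

\begin{itemize}
\item[{\bf [H1]}] (\emph{genuine fluctuations}) The symmetric part of $D(z)$ is positive definite
for every $z$.
\item[{\bf [H2]}] (\emph{spreading of the noise}) The fields $V_i$ and $[V_i,Y_0]$ together span
$T_zN$ for every $z$.
\end{itemize}

Let $V_i^*$ be the adjoint of $V_i$ in $L^2(\nu)$. Let $Z_t$ be the diffusion on $N$ with generator
\begin{equation}\label{eq:L}
L=Y_0-\eps\sum_{i,j}V_i^*D_{ij}V_j ,
\end{equation}
and let $\cP_t$ be its semigroup. The only randomness in \eqref{eq:system} is the initial condition.
We take $\xi_0$ with law $\psi\mu$, where $\psi$ is a smooth probability density, and $Z_0$ with law
$\bar\psi\nu$.

\begin{thm}\label{thm:main}
Assume {\bf [H0--H2]} and let $f_1,\dots,f_l\in C^\infty(N)$. There are $C,c,\eps_0>0$ such that for
all $\eps<\eps_0$ and all $0\le t_1\le\dots\le t_l<\infty$,
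\[
\Big|\,\E\prod_{i=1}^l f_i(z_{t_i})-\E\prod_{i=1}^l f_i(Z_{t_i})\Big|\le C\sqrt\eps .
\]
Moreover $\big|\E f_1(z_t)-\int f_1\,d\nu\big|\le C(e^{-c\eps t}+\sqrt\eps)$ for all $t\ge0$.
\end{thm}

\begin{itemize}
\item The main example is a heavy particle. Let $B$ be a closed connected manifold of dimension
$d\ge2$, and let $g_Q$, $Q\in\T^n$, be a smooth family of negatively curved metrics on $B$. Consider
\[
H=\frac{\eps^2}{2}|\Pi|^2+U(Q)+\frac12|p|_{g_Q}^2,\qquad (Q,\Pi)\in T^*\T^n,\quad (q,p)\in T^*B,
\]
on an energy level $H=E>\min U$. Put $P=\eps\Pi$ and $z=(Q,P)$, and let $t$ be $\eps$ times the
physical time. The energy of the bath and the domain of $z$ are
\[
e(z)=E-U(Q)-\tfrac12|P|^2,\qquad \Omega=\{e>0\}.
\]
Let $\cV(Q)$ be the volume of $g_Q$. The microcanonical measure $\mu$ projects to the measure $\nu$ with
density proportional to $w=\cV e^{d/2-1}$.

Let $b_i$ be the function $(\partial_{Q_i}g_Q)(v,v)$ on the unit tangent bundle of $g_Q$, minus its mean.
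Let $G(Q)$ be the Green--Kubo matrix of $b_1,\dots,b_n$ for the unit speed geodesic flow. It is symmetric,
because the $b_i$ are even in $v$. With $D=2^{-1/2}e^{3/2}G$, the \emph{Langevin equation} is
\begin{equation}\label{eq:langevin}
\begin{aligned}
dQ&=P\,dt,\\
dP&=\Big(-\nabla U+\frac{2e}{d}\nabla\log\cV\Big)dt-\eps\,\frac{d+1}{2e}\,DP\,dt+\sqrt{2\eps D}\,d\beta_t ,
\end{aligned}
\end{equation}
where $\beta_t$ is a Brownian motion. Its solution $Z_t$ never leaves $\Omega$.

\begin{thm}\label{thm:particle}
Assume that $G(Q)$ is positive definite for every $Q$. Let the initial law be $\psi\mu$, with $\psi$ a smooth
probability density supported in $\{e>0\}$, and give $Z_0$ the law of $z_0$.
\begin{enumerate}
\item For every $T>0$ and $f_1,\dots,f_l\in C(\overline\Omega)$,
\[
\lim_{\eps\to0}\ \sup_{0\le t_1\le\dots\le t_l\le T/\eps}\
\Big|\,\E\prod_i f_i(z_{t_i})-\E\prod_i f_i(Z_{t_i})\Big|=0 .
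\]
\item If $\Omega$ is connected, then for every $f\in C(\overline\Omega)$,
\[
\lim_{T\to\infty}\ \limsup_{\eps\to0}\ \Big|\,\E f(z_{T/\eps})-\int f\,d\nu\Big|=0 .
\]
\end{enumerate}
\end{thm}

\item The time $t=T/\eps$ is $T$ times the mass in physical units. Under $\nu$ the mean kinetic energies of
the particle and of the bath are in the ratio $n:d$. So part 2 includes equipartition. Thermalization cannot
happen faster, since the adiabatic invariant hardly moves for $t\ll\eps^{-1}$ (Lemma \ref{lem:tight}).

\item We use two standard facts on geodesic flows of negative curvature. The Green--Kubo variance of a smooth
function with zero mean vanishes if and only if the function has zero integral over every closed geodesic. This
follows from exponential mixing \cite{Li1} and the Liv\v sic theorems. Next, a function on $B$ with this property
is zero, and a one-form with this property is exact \cite{CS}. Hence $G>0$ for
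\[
g_Q=\exp\Big(\sigma\sum_i\big(u_i\cos2\pi Q_i+u_i'\sin2\pi Q_i\big)\Big)g,
\]
if $g$ is negatively curved, $\sigma\neq0$ is small, and the functions $1,u_i,u_i'$ on $B$ are linearly independent.

\item The antisymmetric part of $D$ adds a first order term to \eqref{eq:L}. In Hamiltonian examples this is the
geometric magnetism of \cite{BR}.

\item Theorem \ref{thm:particle} is not uniform in time and gives no rate, because hyperbolicity degenerates as
$e\to0$. We do not prove ergodicity for fixed $\eps$, and we do not treat baths with hard collisions.
\end{itemize}

\section{Strategy of the proof}

\subsection{The normal form}

Put $h=\sqrt\eps$. This is the distance over which the noise spreads the slow variable in unit time, so we count
each derivative in $z$ as $h^{-1}$. We construct an operator $\cJ$, close to the identity, that takes functions on
$N$ to functions on $\cM$. Up to an error $h^3$, it intertwines the vector field \eqref{eq:system} with an operator
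\[
L+h\sum_i(hV_i)^*\,\Gamma_i
\]
on $N$. The correction to $L$ is in divergence form because $\mu$ is invariant, and this is essential. The
coefficients of $\cJ$ solve cohomological equations over the frozen flow. They are large pointwise, but their
averages over unstable discs are bounded.

\subsection{The martingale problem}

If $F$ solves the backward equation of the corrected operator, then $\cJ F_{t-\tau}(\xi_\tau)$ has almost constant
expectation in $\tau$, also after multiplication by a function of the past. It remains to compare $F$ with
$\cP_tF_0$. The field $Y_0$ is antisymmetric in $L^2(\nu)$, so the total dissipation
$\int_0^\infty\|hV_iF\|^2dt$ is bounded whatever its dynamics may be. By {\bf [H2]} the same holds for all
derivatives at scale $h$. A perturbation in divergence form of size $h$ therefore changes $F$ by $O(h)$ for all time.

\subsection{The region of low energy}

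For the heavy particle we alter the system where the bath is almost at rest, so that Theorem \ref{thm:main} applies.
We then show that few orbits reach the altered region before time $T/\eps$.

\subsection{Plan of the rest of the paper}

Section \ref{sec:NF} contains the normal form. Section \ref{sec:MP} proves Theorem \ref{thm:main}, and Section
\ref{sec:HP} proves Theorem \ref{thm:particle}. The two hyperbolic estimates used there, Propositions \ref{prop:R}
and \ref{prop:true}, are proved in the appendices. Constants never depend on $\eps$ or on time, and $\eps$ is small.

\section{The Normal Form Theorem}\label{sec:NF}

\subsection{A class of coefficients}

Let $E^u,E^s$ be the strong unstable and stable bundles in the fibers. For $\dot z\in TN$ set
\[
\sigma(\dot z)=-\int_0^\infty D\varphi_{-s}\big[(\partial_zX\cdot\dot z)^u\circ\varphi_s\big]\,ds\in E^u ,
\]
where the superscript denotes the unstable component. Let $E^{cs}$ be spanned by $E^s$, $X$ and the vectors
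$(\sigma(\dot z),\dot z)$. By the variational equation, $T\cM=E^u\oplus E^{cs}$ is a continuous
$\varphi_s$-invariant splitting, and
\begin{equation}\label{eq:cs}
\|D\varphi_s|E^{cs}\|\le C(1+s),\qquad s\ge0 .
\end{equation}

A \emph{$(q,K)$-pair} consists of a smooth map $\gamma$ from the unit ball of $\R^{\dim E^u}$ to $\cM$ and a smooth
function $\rho$ supported in the ball of radius $1/2$, such that
\[
\|\gamma\|_{C^{q+1}}\le K,\qquad \|\rho\|_{C^q}\le K,\qquad
\operatorname{dist}(D\gamma\,v,E^{cs})\ge|v|/K\quad\text{for all }v .
\]
Fix finitely many vector fields spanning $T\cM$. Let $\|u\|_{p,q,K}$ be the supremum of
$|\int\rho\cdot(u'\circ\gamma)|$ over all $(q,K)$-pairs and all derivatives $u'$ of $u$ of order at most $p$ along
these fields. At the price of a larger $K$ we may cut pairs into pieces and work in charts.

Let $\cS$ be the class of smooth functions $u$ on $\cM$, allowed to depend on $\eps$, with the following property:
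\[
\text{for every $p$ there is $q$ such that }\ \sup_\eps\|u\|_{p,q,K}<\infty\ \text{ for every }K .
\]
We call a family of functions \emph{bounded} if it is bounded in $C^\infty$ uniformly in $\eps$. The class $\cS$
contains the bounded families. It is stable under multiplication by them, and under smooth vector fields.

A smooth density on a fiber is a superposition of pairs. Hence, for some $K_0=K_0(q)$,
\begin{equation}\label{eq:super}
\|\bar u\|_{C^p}\le C\|u\|_{p,q,K_0},\qquad
|u|_{-q}:=\sup_{\|v\|_{C^q}\le1}\Big|\int uv\,d\mu\Big|\le C\|u\|_{0,q,K_0}.
\end{equation}
In particular $\bar u$ is bounded when $u\in\cS$.

Fix a smooth probability density $\kappa$ supported in $[1,2]$, and let $\kappa_0(s)=\int_s^\infty\kappa$ for $s\ge0$.
With $n_\eps=\lfloor\eps^{-1}\rfloor$, define
\[
\Theta u=\int\kappa(s)\,u\circ\varphi_s\,ds,\qquad
\Theta_0u=\int_0^\infty\kappa_0(s)\,u\circ\varphi_s\,ds,\qquad
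R=-\sum_{0\le j<n_\eps}\Theta_0\Theta^j .
\]
Integration by parts gives $X\Theta_0=\Theta-1$, so $XR=1-\Theta^{n_\eps}$. All these operators commute with
$u\mapsto\bar u$ and with multiplication by functions of $z$.

\begin{prop}\label{prop:R}
If $u\in\cS$ and $\bar u=0$, then $Ru\in\cS$, and $XRu-u\in\eps^A\cS$ for every $A$. The matrix $D$ is well defined
and smooth, and $\eps^{-A}(D_{ij}+\overline{a_iRa_j})$ is bounded for every $A$.
\end{prop}

The proof is in Appendix \ref{app:decay}.

\subsection{Statement and proof}

Fix vector fields $E_1,\dots,E_r$ spanning $TN$. For a word $\alpha$, let $E^\alpha$ be the corresponding product and put
$\partial^\alpha=h^{|\alpha|}E^\alpha$. An \emph{$h$-operator of order $s$} is an operator
\[
F\mapsto\sum_{1\le|\alpha|\le s}c_\alpha\,\partial^\alpha F,\qquad F\in C^\infty(N).
\]
It has no term of order zero. Its coefficients are bounded functions on $N$, unless we say that they are in $\cS$.
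Put $A_i=hV_i$, so that $L=Y_0-\sum A_i^*D_{ij}A_j$.

\begin{thm}\label{thm:NF}
There are $h$-operators $\cJ',\mathcal R$ with coefficients in $\cS$, and $h$-operators $\Gamma_i$ of order $3$, such that
$\cJ=1+h\cJ'$ satisfies
\[
(\eps^{-1}X+Y)\,\cJ=\cJ\Big(L+h\sum_iA_i^*\Gamma_i\Big)+h^3\,\mathcal R .
\]
\end{thm}

\begin{proof}
Since $Y$ preserves $\mu$, for $F\in C^\infty(N)$ and $u\in C^\infty(\cM)$ we have
\[
\int F\,\overline{Yu}\,d\nu=-\int u\,YF\,d\mu
=-\int\Big(\bar u\,Y_0F+\sum_i\overline{a_iu}\,V_iF\Big)d\nu .
\]
Taking $u=1$ shows that $Y_0$ preserves $\nu$. For $\bar u=0$ we obtain
\begin{equation}\label{eq:div}
\overline{Yu}=-\sum_iV_i^*\,\overline{a_iu}.
\end{equation}

Let $U_0=1$, and define for $j=0,1,2,3$
\[
L_jF=\overline{YU_jF},\qquad U_{j+1}=-R\Big(YU_j-\sum_{l=0}^jU_lL_{j-l}\Big).
\]
We claim that, for $j\ge1$, $U_j=\sum_{1\le|\alpha|\le j}c_\alpha E^\alpha$ with $c_\alpha\in\cS$ and $\bar c_\alpha=0$.
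Suppose this holds up to $j$. Then $L_0,\dots,L_j$ have bounded coefficients, $L_l$ has order $l+1$, and each kills
constants. So the operator in parentheses has order $j+1$, has coefficients in $\cS$, and kills constants. Its fiber mean
is $L_j-L_j=0$, so we may subtract from each coefficient its mean. As $R$ acts on the coefficients only, Proposition
\ref{prop:R} gives the claim for $j+1$. It also gives
\begin{equation}\label{eq:hom}
XU_{j+1}+YU_j=\sum_{l=0}^jU_lL_{j-l}+O(\eps^\infty),
\end{equation}
where the error kills constants and has coefficients in $\eps^A\cS$ for every $A$.

We have $L_0=Y_0$ and $U_1=-\sum(Ra_j)V_j$. By \eqref{eq:div},
\[
L_jF=-\sum_iV_i^*\,\overline{a_iU_jF},\qquad j\ge1 .
\]
Thus $L_0+\eps L_1$ is $L$, with $D$ changed by $O(\eps^\infty)$. For $j=2,3$ the operator $\eps^jL_j$ has the form
$h^{j-1}\sum A_i^*\Gamma_{ij}$, with $h$-operators $\Gamma_{ij}$ of order $j$. Therefore
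$\sum_{j\le3}\eps^jL_j=L+h\sum A_i^*\Gamma_i$.

Put $\cJ=\sum_{j\le4}\eps^jU_j$. Each $\eps^jU_j$, $j\ge1$, is $h^j$ times an $h$-operator with coefficients in $\cS$. By
\eqref{eq:hom},
\[
(\eps^{-1}X+Y)\cJ-\cJ\sum_{j\le3}\eps^jL_j
=\eps^4YU_4-\sum_{\substack{l\le4,\ j\le3\\ l+j\ge4}}\eps^{l+j}U_lL_j+O(\eps^\infty).
\]
A term on the right with the factor $\eps^i$, $i\ge4$, has order at most $i+1$ and kills constants. It is therefore $h^{i-1}$
times an $h$-operator with coefficients in $\cS$.
\end{proof}

\section{Analysis of the martingale problem}\label{sec:MP}

Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\nu)$, and put
\[
[F]_s^2=\sum_{1\le|\alpha|\le s}\|\partial^\alpha F\|^2,\qquad \|F\|_s^2=\|F\|^2+[F]_s^2 .
\]

\subsection{Averages along the true orbits}

\begin{prop}\label{prop:true}
Let $c\in\cS$, $\psi\in C^\infty(\cM)$ and $l\ge1$. There are $q,C$ such that, for all $t_1,\dots,t_l\in[0,t]$ and all
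$\Psi\in C^\infty(N^l)$,
\[
\Big|\int\psi(\xi_0)\,c(\xi_t)\,\Psi(z_{t_1},\dots,z_{t_l})\,d\mu(\xi_0)\Big|
\le C\int\Psi^*(z_{t_1},\dots,z_{t_l})\,d\mu(\xi_0),
\]
where $\Psi^*(\mathbf z)=\max_{0\le j\le q}\ \sup_{d(\mathbf z',\mathbf z)\le C\eps}\ \eps^j|\nabla^j\Psi(\mathbf z')|$.
\end{prop}

The proof is in Appendix \ref{app:discs}. Let $\omega=\prod f_i(z_{t_i})$ be a product of fixed smooth functions, with all
$t_i\le t$. Apply the proposition to $\omega F(z_t)$. Since $\mu$ is invariant, the right side is at most $C\int F^*d\nu$. The
Sobolev inequality on balls of radius $Ch$ bounds this by $C\|F\|_s$, with $s=q+\dim N$. So for each $h$-operator $\Lambda$
with coefficients in $\cS$ there is $s$ such that
\begin{equation}\label{eq:weak}
\big|\E[\omega\,F(z_t)]\big|\le C\|F\|_s,\qquad \big|\E[\omega\,(\Lambda F)(\xi_t)]\big|\le C[F]_s .
\end{equation}

\subsection{The energy estimate}

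\begin{lem}\label{lem:energy}
Let $s\ge1$, and let $F$ be a smooth solution of $(\partial_t-L)F=\sum A_i^*G_i$ for $t\ge0$. Then
\[
\sup_t\|F_t\|_s^2+\int_0^\infty[F_t]_s^2\,dt\le C\cK,\qquad
\cK=\|F_0\|_s^2+\int_0^\infty\|G_t\|_s^2\,dt .
\]
\end{lem}

\begin{proof}
Suprema and integrals are taken over a finite time interval, whose length does not affect the constants. We write $AF$ for
the vector $(A_iF)$, and put $\cT=\cK+\int[F]_s^2$.

\emph{Step 1: the basic inequality.} Since $Y_0$ is antisymmetric,
\[
\tfrac12\tfrac{d}{dt}\|F\|^2=-\langle DAF,AF\rangle+\langle G,AF\rangle .
\]
By {\bf [H1]},
\begin{equation}\label{eq:E0}
\sup\|F\|^2+\int\|AF\|^2\le C\cK .
\end{equation}

Let $\Lambda$ be a time independent $h$-operator of order $s$. Then
\begin{equation}\label{eq:comm}
(\partial_t-L)\Lambda F=\sum_iA_i^*G_i^\Lambda+[\Lambda,Y_0]F+H^\Lambda ,
\end{equation}
where
\[
G_i^\Lambda=\Lambda G_i-\sum_j[\Lambda,D_{ij}A_j]F,\qquad
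H^\Lambda=\sum_i[\Lambda,A_i^*]\Big(G_i-\sum_jD_{ij}A_jF\Big).
\]
Both $[\Lambda,Y_0]$ and $h^{-1}[\Lambda,D_{ij}A_j]$ are $h$-operators of order $s$. So is $h^{-1}[\Lambda,A_i^*]$, up to a bounded
term of order zero. Hence
\[
\|G^\Lambda\|\le C(\|G\|_s+h[F]_s),\qquad \|H^\Lambda\|\le Ch(\|G\|_s+\|AF\|_s).
\]
Pairing \eqref{eq:comm} with $\Lambda F$ gives
\begin{equation}\label{eq:E1}
\sup\|\Lambda F\|^2+\int\|A\Lambda F\|^2
\le C\cK+C\int\|G^\Lambda\|^2+C\int\big([F]_s+\|H^\Lambda\|\big)\|\Lambda F\| .
\end{equation}
Sum this over $\Lambda=\partial^\alpha$, $1\le|\alpha|\le s$, and add \eqref{eq:E0}. Use
$\|AF\|_s\le C\sum_{|\alpha|\le s}\|A\partial^\alpha F\|+Ch[F]_s$, and absorb the term containing $h\|AF\|_s$. We obtain
\begin{equation}\label{eq:E2}
\sup\|F\|_s^2+\int\|AF\|_s^2\le C\cT,\qquad
\int\big(\|G^\Lambda\|^2+\|H^\Lambda\|^2\big)\le C(\cK+h^2\cT).
\end{equation}
It remains to prove $\cT\le C\cK$. We argue by induction on $s$, so we may assume
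\begin{equation}\label{eq:ind}
\int\big(\|AF\|_{s-1}^2+[F]_{s-1}^2\big)\le C\cK .
\end{equation}
For $s=1$ this is \eqref{eq:E0}.

\emph{Step 2: the directions of the noise.} Fix $i$ and a word $\alpha$ of length $s-1$. Put
\[
\Lambda_1=A_i\partial^\alpha,\qquad \Lambda_2=[A_i,Y_0]\partial^\alpha,\qquad F_1=\Lambda_1F,\qquad F_2=\Lambda_2F .
\]
By \eqref{eq:ind}, $\int\|F_1\|^2\le C\cK$. So \eqref{eq:E1} and \eqref{eq:E2} give
\begin{equation}\label{eq:E3}
\sup\|F_1\|^2+\int\|AF_1\|^2\le C\cU,\qquad \cU=\sqrt{\cK\cT}+h^2\cT .
\end{equation}
Note that $\cK\le\cU$. For $F_2$ they give $\sup\|F_2\|^2+\int(\|F_2\|^2+\|AF_2\|^2)\le C\cT$.

\emph{Step 3: the directions of the brackets.} We have $[\Lambda_1,Y_0]F=F_2+F_3$, where $F_3=A_i[\partial^\alpha,Y_0]F$. By
\eqref{eq:ind}, $\int\|F_3\|^2\le C\cK$. Differentiate $\langle F_1,F_2\rangle$ using \eqref{eq:comm}. The two terms in which $Y_0$
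acts on $F_1$ or $F_2$ cancel, and
\begin{align*}
\tfrac{d}{dt}\langle F_1,F_2\rangle=\|F_2\|^2
&+\langle G^{\Lambda_1}-DAF_1,\,AF_2\rangle+\langle AF_1,\,G^{\Lambda_2}-DAF_2\rangle\\
&+\langle F_3+H^{\Lambda_1},\,F_2\rangle+\langle F_1,\,[\Lambda_2,Y_0]F+H^{\Lambda_2}\rangle .
\end{align*}
In each of the four scalar products on the right, the first factor is $O(\sqrt\cU)$ and the second is $O(\sqrt\cT)$ in $L^2$ of
space and time. Also $\sup|\langle F_1,F_2\rangle|\le C\sqrt{\cU\cT}$. Therefore $\int\|F_2\|^2\le C\sqrt{\cU\cT}$.

By {\bf [H2]}, each $E_j$ is a combination of the $V_i$ and $[V_i,Y_0]$ with smooth coefficients. Summing over $i$ and $\alpha$, and
using \eqref{eq:ind}, we get $\cT\le C\cK+C\sqrt{\cU\cT}$. Hence $\cT\le C\cU=C\sqrt{\cK\cT}+Ch^2\cT$. For small $h$ this gives
$\cT\le C\cK$.
\end{proof}

With $G=0$ the lemma gives $\|\cP_tf\|_s\le C\|f\|_s$. If $\int f\,d\nu=0$, the Poincar\'e inequality gives
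$\eps\|\cP_tf\|_s^2\le C[\cP_tf]_s^2$. Thus
\[
t\|\cP_tf\|_s^2\le C\int_0^t\|\cP_\tau f\|_s^2\,d\tau\le C\eps^{-1}\|f\|_s^2 ,
\]
and the semigroup property yields
\begin{equation}\label{eq:gap}
\|\cP_tf\|_s\le Ce^{-c\eps t}\|f\|_s\qquad\text{if }\int f\,d\nu=0 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{lem}\label{lem:markov}
Let $\omega=\prod f_i(z_{t_i})$ be as above, with all $t_i\le t'\le t$. There is $s_0$ such that, for all $f\in C^\infty(N)$,
\[
\big|\E[\omega\,f(z_t)]-\E[\omega\,(\cP_{t-t'}f)(z_{t'})]\big|\le Ch\,\|f\|_{s_0} .
\]
\end{lem}

\begin{proof}
Choose $s$ large enough for the uses of \eqref{eq:weak} below, and put $s_0=s+8$. We may assume $\int f\,d\nu=0$ and
$\|f\|_{s_0}=1$. Let $\mathcal N=h\sum A_i^*\Gamma_i$. Put $F^0_\tau=\cP_\tau f$, and for $j=1,2$ solve
\[
(\partial_\tau-L)F^j=\mathcal NF^{j-1},\qquad F^j_0=0 .
\]
Since $\|\Gamma_iF\|_s\le C[F]_{s+3}$, Lemma \ref{lem:energy} gives
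\begin{equation}\label{eq:hier}
\sup_\tau\|F^j_\tau\|_s^2+\int_0^\infty[F^j_\tau]_s^2\,d\tau\le Ch^{2j},\qquad j=0,1,2 .
\end{equation}
The sources have zero mean. So Duhamel's formula and \eqref{eq:gap} also give
\begin{equation}\label{eq:tail}
\|F^j_\tau\|_s\le C(1+\tau)^2e^{-c\eps\tau}.
\end{equation}

The sum $F=F^0+F^1+F^2$ satisfies $(L+\mathcal N-\partial_\tau)F=\mathcal NF^2$. By Theorem \ref{thm:NF}, for $t'\le\tau\le t$,
\[
\frac{d}{d\tau}\E\big[\omega\,(\cJ F_{t-\tau})(\xi_\tau)\big]
=\E\big[\omega\,(\cJ\mathcal NF^2_{t-\tau}+h^3\mathcal RF_{t-\tau})(\xi_\tau)\big].
\]
By \eqref{eq:weak}, the right side is at most $Ch[F^2_{t-\tau}]_s+Ch^3[F_{t-\tau}]_s$ in absolute value. We integrate this in $\tau$.
By \eqref{eq:hier} and the Cauchy--Schwarz inequality, the range $t-\tau\le\eps^{-2}$ contributes at most $Ch^3\eps^{-1}=Ch$. By
\eqref{eq:tail}, the remaining range contributes $O(\eps^\infty)$. Thus
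\[
\big|\E[\omega\,(\cJ f)(\xi_t)]-\E[\omega\,(\cJ F_{t-t'})(\xi_{t'})]\big|\le Ch .
\]
By \eqref{eq:weak} and \eqref{eq:hier}, replacing $\cJ$ by $1$ and $F$ by $F^0$ costs $O(h)$.
\end{proof}

Define $\hat f_l=f_l$ and $\hat f_i=f_i\cdot\cP_{t_{i+1}-t_i}\hat f_{i+1}$. The norms $\|\hat f_i\|_{s_0}$ are bounded. Apply Lemma
\ref{lem:markov} on $[t_{l-1},t_l],\dots,[t_1,t_2],[0,t_1]$ in turn. This gives
\[
\E\prod_if_i(z_{t_i})=\int\bar\psi\,\cP_{t_1}\hat f_1\,d\nu+O(h)=\E\prod_if_i(Z_{t_i})+O(h).
\]
The last claim of the theorem follows from \eqref{eq:gap}.\qed

\subsection{First integrals of the averaged flow}

\begin{lem}\label{lem:tight}
Let $f\in C^\infty(N)$ satisfy $Y_0f=0$. Then the processes $\tau\mapsto f(z_{\tau/\eps})$ are tight in $C[0,T]$ for every $T$.
\end{lem}

\begin{proof}
Since $\psi$ is bounded, we may take $\psi=1$, which makes the process stationary. Put $\Delta_t=f(z_t)-f(z_0)$ and
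$M_j(t)=\E\Delta_t^j$. Treat $z_0$ as a parameter and let $F=(f-f(z_0))^j$, so that $Y_0F=0$. By \eqref{eq:hom} with index $0$,
\[
(\eps^{-1}X+Y)(F+\eps U_1F)=\eps YU_1F+O(\eps^\infty).
\]
Along the orbit, $U_1F$ and $\eps^{-1}$ times the right side are sums of terms $c(\xi_t)\Delta_t^{i}$, with $c\in\cS$ and
$i\in\{j-1,j-2\}$. By Proposition \ref{prop:true}, such a term has expectation $O(\E(|\Delta_t|+\eps)^i)$.

For $j=2$ we obtain $M_2(t)\le C\eps(1+t)$. For $j=4$, since $\Delta_t$ is bounded,
\[
M_4(t)\le C\eps\big(M_2(t)+\eps^2\big)+C\eps\int_0^t\big(M_2(\tau)+\eps^2\big)d\tau\le C\eps^2(1+t)^2 .
\]
Trivially $M_4(t)\le Ct^4$ as well. The two bounds imply $M_4(t)\le C(\eps t)^{4/3}$ for $\eps t\le1$, and Kolmogorov's criterion applies.
\end{proof}

\section{The heavy particle}\label{sec:HP}

\subsection{The averaged system}

Let $\Sigma$ be the bundle of rays in $T^*B$. The part $p\ne0$ of the energy level is $\Sigma\times\Omega$. The conditional measure $m_z$ is
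the normalized Liouville measure $m_Q$ of $g_Q$. Let $X_Q$ generate the unit speed geodesic flow of $g_Q$, and let $v$ be the unit velocity.

The force on the particle is $-\partial_{Q_i}U+e\,(\partial_{Q_i}g_Q)(v,v)$. The mean of $(\partial_{Q_i}g_Q)(v,v)$ is
$\frac2d\partial_{Q_i}\log\cV$. So Hamilton's equations have the form \eqref{eq:system}, with
\[
X=\sqrt{2e}\,X_Q,\qquad Y=Y_0+\sum_ie\,b_i\,\partial_{P_i},\qquad
Y_0=P\cdot\partial_Q+\Big(\frac{2e}d\nabla\log\cV-\nabla U\Big)\cdot\partial_P .
\]
Both fields preserve $\mu$. The Green--Kubo matrix is $e^2(2e)^{-1/2}G=D$, and
\[
L=Y_0+\eps\,w^{-1}\dv_P(wD\nabla_P).
\]
This is the generator of \eqref{eq:langevin}, because $\nabla_Pe=-P$.

The adiabatic invariant is $I=\cV^{1/d}e^{1/2}$. The sets $\{I\ge\delta\}$ are compact and exhaust $\Omega$. A direct computation gives
$Y_0I=0$ and
\[
L(-\log I)=\eps\Big(\frac{\operatorname{tr}D}{2e}-\frac{(d-1)\,DP\cdot P}{4e^2}\Big)\le C\eps .
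\]
As $-\log I$ is bounded below, optional stopping shows that, for small $\delta$,
\begin{equation}\label{eq:exit}
\mathbb P\Big\{\min_{t\le T/\eps}I(Z_t)\le3\delta\Big\}\le\ell(\delta,T):=\frac{C(1+T)}{\log(1/\delta)} .
\end{equation}
Here $C$ does not depend on $\delta$ or $T$. In particular $Z_t$ stays in $\Omega$.

\subsection{Extension to a closed manifold}

Fix a small $\delta>0$. Make $P$ periodic with a large period, so that $\overline\Omega$ lies in a torus $N$. Put $I=0$ outside $\Omega$.
We choose the following objects.
\begin{itemize}
\item Smooth positive functions $\tilde e,\tilde w$ on $N$, equal to $e,w$ on $\{I\ge\delta/4\}$. We arrange that the integral of
$\tilde w$ over $\{I<\delta/4\}$ tends to $0$ with $\delta$.
\item A smooth function $\chi$ of $I$, equal to $0$ for $I\le\delta/4$ and to $1$ for $I\ge\delta/2$.
\item A smooth function $\chi_1$ of $I$, equal to $1$ for $I\le\delta/2$, positive for $I<\delta$, and zero for $I\ge\delta$.
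\item One-forms $\vartheta_1,\dots,\vartheta_n$ on $B$ whose exterior derivatives are linearly independent.
\end{itemize}
Let $\tilde\mu$ be the normalization of $\tilde w\,dz\,dm_Q$, and $\tilde\nu$ its projection. Set $\tilde X=\sqrt{2\tilde e}\,X_Q$ and
\[
Y'=\chi Y_0+\sum_i\tilde e\,b_i\,\partial_{P_i}+\sum_i\vartheta_i(v)\,\chi_1\partial_{Q_i}.
\]
The fiber mean of $\dv_{\tilde\mu}Y'$ equals $\dv_{\tilde\nu}(\chi Y_0)$, which is zero because $Y_0I=0$. Also $\dv_{\tilde\mu}Y'$ vanishes over
$\{I\ge\delta\}$. Solving a Poisson equation on each fiber, we find a smooth field $Y''$, tangent to the fibers and zero over $\{I\ge\delta\}$,
such that $\tilde Y=Y'+Y''$ preserves $\tilde\mu$. So {\bf [H0]} holds for $\tilde X,\tilde Y$.

We take as noise directions the $2n$ fields $\partial_{P_i}$ and $\chi_1\partial_{Q_i}$. They span $TN$ where $I<\delta$. Where $I\ge\delta$ we have
$[\partial_{P_i},Y_0]=\partial_{Q_i}$ modulo the $\partial_{P_j}$. This proves {\bf [H2]}.

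Suppose that $\sum c_ib_i+\sum c_i'\vartheta_i(v)$ has zero variance. Then it has zero integral over every closed geodesic. Reversing the
orientation of the geodesics shows that its even and odd parts have this property separately. The first gives $c=0$, because $G>0$. The second
makes $\sum c_i'\vartheta_i$ exact, so $c'=0$. This proves {\bf [H1]}.

Hence Theorem \ref{thm:main} applies to the extended system, with constants that depend on $\delta$. Over $\{I\ge\delta\}$, the extended system is
the Hamiltonian one, and its diffusion is \eqref{eq:langevin}.

\subsection{Proof of Theorem \ref{thm:particle}}

\emph{Part 1.} Let $f$ be a smooth nondecreasing function of $I$, constant for $I\le\delta/4$ and equal to $I$ for $I\ge\delta/2$. It is a first
integral of $\chi Y_0$. Take a smooth $\theta$ with $1_{[3\delta,\infty)}\le\theta\le1_{[2\delta,\infty)}$, and a finite grid $\{\tau_j\}$ in $[0,T]$.
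Theorem \ref{thm:main} and \eqref{eq:exit} give, for the extended system,
\[
\liminf_{\eps\to0}\ \E\prod_j\theta\big(f(z_{\tau_j/\eps})\big)\ge1-\ell(\delta,T).
\]
By Lemma \ref{lem:tight}, the probability that $f$ varies by $\delta$ between adjacent grid times tends to $0$ with the mesh, uniformly in $\eps$.
Therefore
\begin{equation}\label{eq:exit2}
\limsup_{\eps\to0}\ \mathbb P\Big\{\min_{t\le T/\eps}I(z_t)\le\delta\Big\}\le\ell(\delta,T).
\end{equation}
Outside this event the extended and the Hamiltonian orbits agree up to time $T/\eps$.

By uniform approximation we may assume that the $f_i$ are smooth on $N$. Theorem \ref{thm:main}, \eqref{eq:exit} and \eqref{eq:exit2} then bound the
upper limit in part 1 by $C\ell(\delta,T)$. Let $\delta\to0$.

\emph{Part 2.} We may assume that $f$ is smooth on $N$ and $|f|\le1$. Suppose that the upper limit stays above a positive constant along a sequence
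$T_j\to\infty$. Choose $\delta_j\to0$ with $\ell(\delta_j,T_j)\to0$. Let $\cP^j$ and $\nu_j$ be the semigroup and the measure of the $j$-th extension,
and put $F^j_t=\cP^j_tf-\int f\,d\nu_j$. Note that $\nu_j\to\nu$ in total variation.

By \eqref{eq:exit2} and Theorem \ref{thm:main}, we can choose $\eps_j\to0$ so that $\|F^j_t\|_{L^2(\nu_j)}\ge c>0$ at $t=T_j/\eps_j$. This norm decreases
in $t$, so the bound holds at all earlier times. Also $|F^j|\le2$.

The energy identity bounds the integral of $\eps_j\langle DVF^j,VF^j\rangle_{L^2(\nu_j)}$ over $[0,T_j/\eps_j]$ by a constant. So there is a unit time
interval on which the integral of $\langle DVF^j,VF^j\rangle$ is $O(1/T_j)$. Translate it to $(0,1)$. On a given compact subset of $\Omega$ the extension
changes nothing for large $j$. Hence, in $L^2_{\rm loc}((0,1)\times\Omega)$,
\[
\nabla_PF^j\to0,\qquad (\partial_t-P\cdot\nabla_Q)F^j=G_0^j+\dv_PG^j,\qquad G_0^j,\,G^j\to0 .
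\]

We now use the kinetic compactness theorem \cite{Bou}: if $F^j$, $\nabla_PF^j$, $G^j_0$ and $G^j$ are bounded in $L^2_{\rm loc}$ and satisfy this transport
equation, then $F^j$ is precompact in $L^2_{\rm loc}$. A limit $F$ satisfies $\nabla_PF=0$ and $\partial_tF=P\cdot\nabla_QF$. It is therefore locally constant,
and so constant. The $F^j$ are uniformly bounded and $\nu_j\to\nu$, so $F$ has zero mean and norm at least $c$. This is a contradiction.\qed

\appendix

\section{Iterates of unstable discs}\label{app:discs}

The first lemma is a form of the usual graph transform estimates.

\begin{lem}\label{lem:geom}
Let $\Phi$ be a diffeomorphism of $\cM\times\R^m$, $m\ge0$, such that $D\Phi$, $D\Phi^{-1}$ and all their derivatives are bounded. Let $W_0$ be an immersed
disc and $W_n=\Phi^nW_0$. Let $\mathsf N^j$ be the map induced by $D\Phi^j$ from the normal space of $W_n$ to that of $W_{n+j}$. Suppose that for some
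$\lambda>1$, along every orbit and for all $n,j\ge0$,
\[
\|D\Phi^{-j}|TW_{n+j}\|\le C_0\lambda^{-j},\qquad
\|\mathsf N^j\|\,\|D\Phi^{-j}|TW_{n+j}\|\le C_0\lambda^{-j}.
\]
Then the following hold for every $r\ge2$. The constants depend only on $r$, $C_0$, $\lambda$, the bounds on $\Phi$, and the $r$-jets of $W_0$.
\begin{enumerate}
\item The $r$-jets of $W_n$ are bounded.
\item The derivatives of orders $1,\dots,r$ of $\Phi^{-j}:W_{n+j}\to W_n$ are $O(\lambda^{-j})$.
\item Let $J_n$ be the density on $W_n$ of the image of the volume of $W_0$. The derivatives of $\log J_n$ of orders $1,\dots,r-1$ are bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Follow one orbit. In normal coordinates at its $n$-th point, write $W_n$ as the graph of a map $\mathsf G_n$ over its tangent space. Let $\mathsf f_n$ be
$\Phi^{-1}:W_{n+1}\to W_n$ in these coordinates, and let $\Phi_2$ be the normal component of $\Phi$. Then
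$\mathsf G_{n+1}=\Phi_2(\mathsf f_n,\mathsf G_n\circ\mathsf f_n)$. At the origin, $D\mathsf G_n$ and the tangential derivative of $\Phi_2$ vanish. So at the origin,
for $i\ge2$,
\[
D^i\mathsf G_{n+1}=\mathsf N^1\circ D^i\mathsf G_n\circ(D\mathsf f_n)^{\otimes i}+\dots
\]
The omitted terms involve only derivatives of $\Phi$, and derivatives of $\mathsf G_n,\mathsf f_n$ of order below $i$. The jet of $\mathsf f_n$ is controlled by the
jet of $\mathsf G_n$ of the same order. Iterating and summing a geometric series proves 1 by induction on $i$.

For 2, write $\Phi^{-j-1}=\Phi^{-1}\circ\Phi^{-j}$ along the discs. Its $i$-th derivative is $D\mathsf f\cdot D^i\Phi^{-j}$, plus products of at least two lower
derivatives of $\Phi^{-j}$. By induction on $i$ these products are $O(\lambda^{-2j})$, and summation gives 2.

Finally, $\log J_n$ is a sum over $j<n$ of functions with bounded derivatives composed with $\Phi^{-j}$. So 3 follows from 2.
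\end{proof}

We use the lemma as follows. Let $\rho$ be a function on $W_0$, bounded in $C^r$ and supported at a definite distance from the boundary. The image of
$\rho\,d\mathrm{vol}$ has density $(\rho\circ\Phi^{-n})J_n$, and its support stays at a definite distance from $\partial W_n$. Cover this support, with bounded
multiplicity, by small discs $W_{n,i}\subset W_n$ of a fixed radius, and take a uniformly smooth partition of unity. The measure splits into pieces whose
densities satisfy
\begin{equation}\label{eq:pieces}
\|\rho_{n,i}\|_{C^{r-2}}\le C\int_{W_{n,i}}J_n,\qquad \sum_i\int_{W_{n,i}}J_n\le C .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:true}]
Use the fast time $s=t/\eps$, in which the vector field is $X+\eps Y$, and write $\xi(s)$ for the orbit. Consider the cone $\{|v^{cs}|\le|v^u|\}$. By \eqref{eq:cs},
for large $s_1$ the map $\varphi_{s_1}$ sends this cone strictly into itself and expands it by a factor exponential in $s_1$. On the normal space of a plane of
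dimension $\dim E^u$ in the cone, it has norm $O(1+s_1)$. For small $\eps$ the time $s_1$ map of $X+\eps Y$ has the same properties.

Using finitely many charts, write $\psi\mu$ as a superposition of pairs whose discs $W$ lie in single fibers and are almost tangent to $E^u$. The same superposition
of the volumes of these discs is at most $C\mu$. The images $W(s)$ of such a disc are tangent to the cone for all $s\ge0$. So Lemma \ref{lem:geom} applies with $m=0$,
uniformly in $\eps$; the remainder of $s$ modulo $s_1$ is put into $W_0$.

In particular, the backward flow $W(s)\to W(s')$ has derivatives of size $O(e^{-c(s-s')})$. Embed $N$ in a Euclidean space, and let $Y^N$ be the $N$-component of $Y$. Then
\[
z_{t_i}=z_0+\eps\int_0^{t_i/\eps}Y^N(\xi(s'))\,ds' ,
\]
and $z_0$ is constant on $W$. Hence, as a function on $W(t/\eps)$, each $z_{t_i}$ has derivatives of size $O(\eps)$ of every positive order.

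Choose $q$ such that $\|c\|_{0,q,K}$ is bounded for every $K$. On each small disc $W_{n,i}$, the $C^q$ norm of $\Psi(z_{t_1},\dots,z_{t_l})$ is at most $C$ times the minimum
of $\Psi^*$ on that disc. After normalization, the disc with the density $\rho_{n,i}\Psi$ is a $(q,K)$-pair with a fixed $K$. By \eqref{eq:pieces}, its contribution to the
integral is at most $C\int_{W_{n,i}}\Psi^*J_n$. Sum over $i$ and integrate over the initial discs.
\end{proof}

The next lemma says that, in our norms, derivatives grow subexponentially under the frozen flow.

\begin{lem}\label{lem:growth}
Given $p,q$, there is $q'$ with the following property. For all $K$ and $\eta>0$ there are $K',C$ such that
\[
\|u\circ\varphi_s\|_{p,q',K}\le Ce^{\eta s}\|u\|_{p,q,K'},\qquad s\ge0 .
\]
\end{lem}

\begin{proof}
Take a $(q',K)$-pair in a chart, and let $m=\dim\cM$. We must bound the derivatives of order at most $p$ at $b=0$ of
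\[
\mathsf I(b)=\int\rho(\zeta)\,(u\circ\varphi_s)(\gamma(\zeta)+b)\,d\zeta,\qquad b\in\R^m .
\]
The idea is to treat $b$ as an extra, weakly unstable variable. Write $s=n+s'$ with $n$ an integer and $0\le s'<1$. For small $\eta',b_0>0$ put
\[
\Phi(\xi,b)=(\varphi_1\xi,\,e^{\eta'}b),\qquad
W_0=\big\{\big(\varphi_{s'}(\gamma(\zeta)+b),\,b\big):\ |b|\le b_0\big\}.
\]
The disc $W_0$ is uniformly transverse to $E^{cs}\times0$. The bundle $E^u\times\R^m$ is expanded at least at the rate $e^{\eta'}$, while \eqref{eq:cs} holds on $E^{cs}$. So all
the $W_n$ are uniformly transverse to $E^{cs}\times0$, and Lemma \ref{lem:geom} applies with $\lambda=e^{\eta'/2}$.

Push forward the measure $\rho(\zeta)\chi(b)\,d\zeta\,db$, where $\chi$ is a bump function equal to $1$ near $0$, and split it as in \eqref{eq:pieces}. By transversality, each piece
has a parametrization $(\zeta,b')\mapsto(\gamma_i(\zeta,b'),b')$ whose slices $\gamma_i(\cdot,b')$ are uniformly transverse to $E^{cs}$. For $q'=q+p+3$, the $\gamma_i$ are bounded in
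$C^{q+p+1}$ and the densities satisfy $\sum_i\|\rho_i\|_{C^{q+p}}\le C$. Disintegration over $b'=e^{\eta'n}b$ gives
\[
e^{-m\eta'n}\,(\chi\mathsf I)(e^{-\eta'n}b')=\sum_i\int\rho_i(\zeta,b')\,u(\gamma_i(\zeta,b'))\,d\zeta .
\]
Differentiate at most $p$ times at $b'=0$. The right side is bounded by $C\|u\|_{p,q,K'}$. So the derivatives of $\mathsf I$ at $0$ are at most
$Ce^{(m+p)\eta'n}\|u\|_{p,q,K'}$. Take $\eta'\le\eta/(m+p)$.
\end{proof}

\section{Decay of correlations and the cohomological equation}\label{app:decay}

We use the following known result.

\begin{lem}[\cite{BL,Bo,DGRS}]\label{lem:resolvent}
There are $r,\sigma_0,C>0$ with the following property. Let $z\in N$, and let $u,v\in C^\infty(\Sigma)$ with $\int u\,dm_z=0$. Put
$\mathsf C(s)=\int v\,(u\circ\varphi_s)\,dm_z$. Then $\widehat{\mathsf C}(\zeta)=\int_0^\infty e^{-\zeta s}\mathsf C(s)\,ds$ extends holomorphically from
$\operatorname{Re}\zeta>0$ to the disc $|\zeta|<\sigma_0$, and is bounded there by $C\|u\|_{C^r}\|v\|_{C^r}$.
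\end{lem}

Indeed, for all vector fields near a given Anosov one, the resolvent continues meromorphically on a single anisotropic Sobolev space. Its poles move continuously, and it is locally
uniformly bounded away from them; see \cite[Theorem 1, Corollary 2 and Section 3]{Bo}. By ergodicity, $0$ is a pole of multiplicity one, and its residue vanishes on $u$. The maximum
principle and the compactness of $N$ give the statement.

We deduce that, uniformly in $z$ and in small $\lambda\ge0$,
\begin{equation}\label{eq:corr}
\Big|\int\kappa^{*n}(s)\,e^{-\lambda s}\,\mathsf C(s)\,ds\Big|\le Ce^{-c_0n}\|u\|_{C^r}\|v\|_{C^r}.
\end{equation}
To see this, put $\tilde\kappa(\zeta)=\int\kappa(s)e^{\zeta s}ds$. For $n\ge1$ and $\sigma>0$ the integral equals
\[
\frac1{2\pi i}\int_{\operatorname{Re}\zeta=\sigma}\tilde\kappa(\zeta)^n\,\widehat{\mathsf C}(\zeta+\lambda)\,d\zeta .
\]
The function $\tilde\kappa$ decays rapidly on vertical lines. For small $\sigma$ we have $|\tilde\kappa|\le1-c$ when $|\operatorname{Re}\zeta|\le\sigma$ and
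$|\operatorname{Im}\zeta|\ge\sigma_0/2$. Push the part $|\operatorname{Im}\zeta|\le\sigma_0/2$ of the contour to $\operatorname{Re}\zeta=-\sigma$, where $|\tilde\kappa|\le e^{-\sigma}$.
This proves \eqref{eq:corr}.

\begin{lem}\label{lem:decay}
Let $u\in\cS$ with $\bar u=0$. For every $p$ there is $q'$ such that, for every $K$, we have $\|\Theta^nu\|_{p,q',K}\le Ce^{-cn}$ with some $C,c>0$.
\end{lem}

\begin{proof}
Let $M_\delta$ be a mollifier at scale $\delta$, defined by a partition of unity and convolution in charts. Small translates of pairs are pairs, with a larger $K$. Hence, for any
indices and any smooth $v$,
\begin{equation}\label{eq:moll}
\|v-M_\delta v\|_{p,q,K}\le C\delta\|v\|_{p+1,q,K'},\qquad
\|M_\delta v\|_{C^i}\le C\delta^{-i-j-\dim\cM}\,|v|_{-j}.
\end{equation}

Choose $q$ such that $\|u\|_{p+1,q,K}$ is bounded for every $K$. Let $q'$ be given by Lemma \ref{lem:growth} for $p+1$ and $q$. Put $v=M_\delta u-\overline{M_\delta u}$. By
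\eqref{eq:super} and \eqref{eq:moll},
\[
\|u-v\|_{p,q,K}\le C\delta\ \text{ for every }K,\qquad \|v\|_{C^{r+p+1}}\le C\delta^{-A},
\]
where $A\ge p+r+\dim\cM$ depends only on $p,q,r$ and the dimension. Since $\bar v=0$, \eqref{eq:corr} gives $|\Theta^nv|_{-r}\le Ce^{-c_0n}\delta^{-A}$. Now write
\[
\Theta^nu=\Theta^n(u-v)+(1-M_{\delta'})\Theta^nv+M_{\delta'}\Theta^nv .
\]
The operator $\Theta^n$ averages the frozen flow over times at most $2n$. So Lemma \ref{lem:growth} and \eqref{eq:moll} give
\[
\|\Theta^nu\|_{p,q',K}\le Ce^{2\eta n}\big(\delta+\delta'\delta^{-A}\big)+C(\delta\delta')^{-A}e^{-c_0n}.
\]
Take $\delta'=\delta^{A+1}$ and $\delta=e^{-c_1n}$, where $c_1A(A+2)=c_0/2$, and then $\eta=c_1/4$. This covers large $n$, and Lemma \ref{lem:growth} covers the others.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:R}]
By Lemmas \ref{lem:growth} and \ref{lem:decay}, the terms $\Theta_0\Theta^ju$ are exponentially small in $j$ in the norms that define $\cS$. Hence $Ru\in\cS$, and
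$XRu-u=-\Theta^{n_\eps}u$ lies in $\eps^A\cS$ for every $A$.

By \eqref{eq:super}, the series $\sum_{n\ge0}\overline{a_i\,\Theta_0\Theta^na_j}$ converges exponentially fast in every $C^p(N)$. The function $-\overline{a_iRa_j}$ is its partial sum of
length $n_\eps$. It remains to identify the sum with $D_{ij}$.

Let $\mathsf C$ be the correlation function with $v=a_i$ and $u=a_j$. On $[0,\infty)$ we have $\sum_{n\ge0}\kappa_0*\kappa^{*n}=1$. So for $\lambda>0$,
\[
\widehat{\mathsf C}(\lambda)=\sum_{n\ge0}\int(\kappa_0*\kappa^{*n})(s)\,e^{-\lambda s}\,\mathsf C(s)\,ds .
\]
Apply \eqref{eq:corr} with $u$ replaced by $\int\kappa_0(s)e^{-\lambda s}a_j\circ\varphi_s\,ds$. It shows that the terms are $O(e^{-c_0n})$ uniformly in small $\lambda$. Let $\lambda\downarrow0$.
\end{proof}

\begin{thebibliography}{DGRS}
\small
\bibitem[An]{An} D. V. Anosov, Averaging in systems of ordinary differential equations with rapidly oscillating solutions, Izv. Akad. Nauk SSSR Ser. Mat. 24 (1960).
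\bibitem[Ba]{Ba} V. I. Bakhtin, Cram\'er asymptotics in the averaging method for systems with fast hyperbolic motions, Proc. Steklov Inst. Math. 244 (2004).
\bibitem[BR]{BR} M. V. Berry, J. M. Robbins, Chaotic classical and half-classical adiabatic reactions: geometric magnetism and deterministic friction, Proc. R. Soc. Lond. A 442 (1993).
\bibitem[Bo]{Bo} Y. Guedes Bonthonneau, Perturbation of Ruelle resonances and Faure--Sj\"ostrand anisotropic space, arXiv:1806.08125.
\bibitem[Bou]{Bou} F. Bouchut, Hypoelliptic regularity in kinetic equations, J. Math. Pures Appl. 81 (2002).
\bibitem[BL]{BL} O. Butterley, C. Liverani, Smooth Anosov flows: correlation spectra and stability, J. Mod. Dyn. 1 (2007).
\bibitem[CK]{CK} O. Castej\'on, V. Kaloshin, Random iteration of maps on a cylinder and diffusive behavior, arXiv:1501.03319.
\bibitem[CD]{CD} N. Chernov, D. Dolgopyat, Brownian Brownian motion I, Mem. Amer. Math. Soc. 198 (2009).
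\bibitem[CS]{CS} C. Croke, V. Sharafutdinov, Spectral rigidity of a compact negatively curved manifold, Topology 37 (1998).
\bibitem[DGRS]{DGRS} N. V. Dang, C. Guillarmou, G. Rivi\`ere, S. Shen, The Fried conjecture in small dimensions, Invent. Math. 220 (2020).
\bibitem[DL1]{DL1} J. De Simoi, C. Liverani, Statistical properties of mostly contracting fast-slow partially hyperbolic systems, Invent. Math. 206 (2016).
\bibitem[DL2]{DL2} J. De Simoi, C. Liverani, Limit theorems for fast-slow partially hyperbolic systems, Invent. Math. 213 (2018).
\bibitem[DLPV]{DLPV} J. De Simoi, C. Liverani, C. Poquet, D. Volk, Fast-slow partially hyperbolic systems versus Freidlin--Wentzell random systems, J. Stat. Phys. 166 (2017).
\bibitem[Do]{Do} D. Dolgopyat, Averaging and invariant measures, Mosc. Math. J. 5 (2005).
\bibitem[DoL]{DoL} D. Dolgopyat, C. Liverani, Energy transfer in a fast-slow Hamiltonian system, Comm. Math. Phys. 308 (2011).
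\bibitem[DGL]{DGL} D. D\"urr, S. Goldstein, J. L. Lebowitz, A mechanical model of Brownian motion, Comm. Math. Phys. 78 (1981).
\bibitem[FKM]{FKM} G. W. Ford, M. Kac, P. Mazur, Statistical mechanics of assemblies of coupled oscillators, J. Math. Phys. 6 (1965).
\bibitem[GL]{GL} S. Gou\"ezel, C. Liverani, Banach spaces adapted to Anosov systems, Ergodic Theory Dynam. Systems 26 (2006).
\bibitem[He]{He} F. H\'erau, Short and long time behavior of the Fokker--Planck equation in a confining potential and applications, J. Funct. Anal. 244 (2007).
\bibitem[Ja]{Ja} C. Jarzynski, Thermalization of a Brownian particle via coupling to low-dimensional chaos, Phys. Rev. Lett. 74 (1995).
\bibitem[Ka]{Ka} T. Kasuga, On the adiabatic theorem for the Hamiltonian system of differential equations in the classical mechanics, Proc. Japan Acad. 37 (1961).
\bibitem[KM]{KM} D. Kelly, I. Melbourne, Deterministic homogenization for fast-slow systems with chaotic noise, J. Funct. Anal. 272 (2017).
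\bibitem[Ki]{Ki} Y. Kifer, Large deviations and adiabatic transitions for dynamical systems and Markov processes in fully coupled averaging, Mem. Amer. Math. Soc. 201 (2009).
\bibitem[Li1]{Li1} C. Liverani, On contact Anosov flows, Ann. of Math. 159 (2004).
\bibitem[Li2]{Li2} C. Liverani, Transport in partially hyperbolic fast-slow systems, arXiv:1803.06137.
\bibitem[Ma]{Ma} R. S. MacKay, Langevin equation for slow degrees of freedom of Hamiltonian systems, in Nonlinear Dynamics and Chaos: Advances and Perspectives, Springer, 2010.
\bibitem[Ott]{Ott} E. Ott, Goodness of ergodic adiabatic invariants, Phys. Rev. Lett. 42 (1979).
\bibitem[PSV]{PSV} G. Papanicolaou, D. Stroock, S. R. S. Varadhan, Martingale approach to some limit theorems, Duke Univ. Math. Ser. III, 1977.
\bibitem[STGR]{STGR} K. Shah, D. Turaev, V. Gelfreich, V. Rom-Kedar, Equilibration of energy in slow-fast systems, arXiv:1704.04954.
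\bibitem[Vi]{Vi} C. Villani, Hypocoercivity, Mem. Amer. Math. Soc. 202 (2009).
\bibitem[Wi]{Wi} M. Wilkinson, Dissipation by identical oscillators, J. Phys. A 23 (1990).
\end{thebibliography}

\end{document}
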